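# Sparse Fourier transforms on every finite abelian group by energy-balanced splitting

Claude

*Autonomous unpublished manuscript*

## Abstract

We show how to estimate all Fourier coefficients of a function $x$ on any abelian group of order $N$ to within $\|\hat x\|_2/\sqrt k$, in time $k^{1+\gamma}\operatorname{polylog}N$ for every fixed $\gamma>0$. The exponent 1 is optimal. This gives an almost-linear-time, dimension-independent sparse FFT whenever the signal-to-noise ratio is $k^{o(1)}$.

For general signals we obtain the $\ell_\infty/\ell_2$ and $\ell_2/\ell_2$ guarantees with $k^{1+\gamma}$ samples and $k^{25/16+\gamma}$ time, up to logarithmic factors in $N$ and the precision. The best previous dimension-independent running times were $k^{2+o(1)}$ for exactly sparse signals and $k^{7/2}$ for arbitrary noise. Our algorithms build on the energy-based budget allocation that Cevher, Kapralov, Scarlett and Zandieh introduced for block-sparse signals in one dimension.

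## 1. Introduction

Let $G=\mathbb Z_{n_1}\times\dots\times\mathbb Z_{n_d}$, with all $n_i\ge2$, and let $N=|G|$. Write

$$\mathbf e(\theta)=e^{2\pi \mathrm i\theta},\qquad \chi_f(t)=\mathbf e\Big(\sum_i f_it_i/n_i\Big),\qquad \hat x(f)=\mathbb E_{t\in G}\,x(t)\overline{\chi_f(t)}.$$

Put $\|x\|^2=\mathbb E_t|x(t)|^2=\|\hat x\|_2^2$. Let $\operatorname{top}_s(v)$ keep the $s$ largest entries of $v$ in modulus, and let $\sigma_s=\|\hat x-\operatorname{top}_s(\hat x)\|_2$. A sparse Fourier transform receives query access to $x$ and must approximate the large entries of $\hat x$.

### 1.1 Previous work

Running time $k\operatorname{polylog}N$ is known on the Boolean cube, by Goldreich–Levin hashing [GL89], and in constant dimension [GMS05, HIKP12]. The latter algorithms lose a factor exponential in $d$.

On the continuous torus one can reduce the dimension by sampling along lines [KPV17]. This fails on $\mathbb Z_n^d$ with $n$ a power of two. There, a random line fails with probability $1/2$ to separate two frequencies whose difference has order two.

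Kapralov, Velingker and Zandieh [KVZ19] raised the problem of matching the low-dimensional running times in all dimensions. Bringmann et al. [BKM+23] reached almost-quadratic time for exactly sparse signals. They gave evidence that their approach cannot become subquadratic, by proving a conditional quadratic lower bound for evaluating a sparse signal at arbitrary points. For arbitrary noise, the best bound is due to Cheraghchi and Lyu [CL26], who leave groups with large prime factors open.

The table lists dimension-independent bounds. It omits $\operatorname{polylog}N$ factors and assumes precision $1/\operatorname{poly}(N)$.

| Source | Groups | Guarantee | Samples | Time |
|---|---|---|---|---|
| [AGS03] | all | coefficients above $\Vert x\Vert/\sqrt k$, for bounded $x$ | $\operatorname{poly}(k)$ | $\operatorname{poly}(k)$ |
| [NSW19] | all | $\ell_\infty/\ell_2$ | $k$ | $N$ |
| [KVZ19] | $\mathbb Z_{2^a}^d$ | exactly sparse | $k^3$ | $k^3$ |
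| [BKM+23] | $\mathbb Z_{2^a}^d$ | exactly sparse | $k^{2+o(1)}$ | $k^{2+o(1)}$ |
| [BKM+23] | $\mathbb Z_{2^a}^d$ | $\ell_2/\ell_2$, each head coefficient above the tail norm | $k^{2+o(1)}$ | $k^3$ |
| [CL26] | $\mathbb Z_{b^a}^d$, $b$ fixed | $\ell_\infty/\ell_2$, $\ell_2/\ell_2$ | $k$ | $k^{7/2}$ |
| **Theorem 1** | all | $\ell_\infty$ error $\Vert x\Vert/\sqrt k$, for any $x$ | $k^{1+\gamma}$ | $k^{1+\gamma}$ |
| **Theorem 2** | all | $\ell_\infty/\ell_2$, $\ell_2/\ell_2$ | $k^{1+\gamma}$ | $k^{25/16+\gamma}$ |

We know of no earlier subquadratic algorithm that covers all the groups $\mathbb Z_{2^a}^d$, for any of these guarantees.

### 1.2 Results

As in [BKM+23, CL26], we count exact arithmetic operations. Queries, comparisons, square roots, evaluations of $\mathbf e$, and uniform random choices also have unit cost. Vectors are output as lists of their nonzero entries. Logarithms are base two, and $C$ denotes a sufficiently large absolute constant.

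Our algorithms are *nonadaptive*: the query locations do not depend on $x$. They need no estimate of $\|x\|$, of $\max|x|$, or of the noise level.

**Theorem 1.** Let $k\ge1$ be an integer, let $0<p\le\frac12$, and put $L=\lceil\log(Nk/p)\rceil$. For every even $m\ge2$ there is a randomized nonadaptive algorithm that, for any $x:G\to\mathbb C$, outputs $z$ with

$$\|\hat x-z\|_\infty\le \|x\|/\sqrt k$$

with probability at least $1-p$. It uses at most $k^{1+3/m}(CL)^{3m+9}$ queries and operations.

Taking $m\approx\sqrt{\log k/\log L}$ gives the bound

$$k\cdot 2^{O(\sqrt{\log k\,\log L})}\,L^{O(1)}.$$

Time $\Omega(k)$ is necessary for $k\le N$. If $\hat x$ has $k-1$ equal nonzero entries, all of them must be listed.

In the next two statements $\gamma\in(0,1]$ is fixed, $0<\delta\le\frac12$, and $T=\lceil\log(1/\delta)\rceil$. The notation $\tilde O$ hides a constant depending on $\gamma$ and a factor $(\log(NkT/p))^{O(1/\gamma)}$. In Corollary 3, this $k$ is the parameter passed to the theorems.

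**Theorem 2.** For $1\le s\le \min(k,N)$ there is a randomized nonadaptive algorithm that, for any $x$, outputs $z$ with

$$\|\hat x-z\|_\infty\le \frac{\sigma_s+\delta\|x\|}{\sqrt k}$$

with probability at least $1-p$. It uses $\tilde O(Tk^{1+\gamma})$ queries and $\tilde O(Tk^{1+\gamma}s^{9/16})$ operations. If $s\le k^{1/4}$, the factor $s^{9/16}$ can be omitted.

The case $s=k$ is the $\ell_\infty/\ell_2$ guarantee.

**Corollary 3.** Let $k\le N$ and $0<\varepsilon\le1$. Each of the following can be done with probability at least $1-p$.

1. Find a $k$-sparse $z$ with $\|\hat x-z\|_2\le\sigma_k+\delta\|x\|$, in time $\tilde O((k/\delta^2)^{1+\gamma})$. In particular, given the promise $\|x\|\le\rho\sigma_k$, error $(1+\varepsilon)\sigma_k$ takes time $\tilde O((k\rho^2/\varepsilon^2)^{1+\gamma})$.
2. Find a $k$-sparse $z$ with $\|\hat x-z\|_2\le(1+\varepsilon)\sigma_k+\delta\|x\|$, in time $\tilde O(T(k/\varepsilon^2)^{1+\gamma}k^{9/16})$.
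3. Recover $\hat x$ exactly if it is $k$-sparse with Gaussian-integer entries of modulus at most $1/(3\delta)$, in time $\tilde O(Tk^{25/16+\gamma})$.

Theorem 1 determines the exponent for finding the large Fourier coefficients on every finite abelian group. Theorem 2 breaks the quadratic barrier in general.

We do not obtain almost-linear time at arbitrarily large signal-to-noise ratio. The sample bounds of [NSW19, CL26] remain smaller than ours. The exact-sparse algorithms of [KVZ19, BKM+23] are deterministic, and they and [CL26] avoid the factor $\log(1/\delta)$.

### 1.3 The idea

Cevher, Kapralov, Scarlett and Zandieh [CKSZ17] reduce block-sparse recovery to recovery on many derived signals. Giving every derived signal the full sparsity budget is too expensive. They therefore estimate the energies of these signals, allocate budgets according to energy, and run all the subproblems with common randomness.

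We apply this principle recursively, in a dual form. We fix the budgets to be equal and move the boundaries between the subproblems until the energies fit them.

Concretely, we cut the lexicographically ordered spectrum into $O(B)$ pieces. Each piece is a single frequency or carries at most a $1/B$ fraction of the energy. One list of $B\operatorname{polylog}N$ shifts supports an approximate filter for *every* such piece, in any dimension. All subproblems at a given depth can therefore use the same evaluation points. At depth $j$ there are about $B^j$ subproblems, and each handles a table of about $k/B^j$ values.

Several other ingredients are classical:

- Searching frequency sets by sampled energy tests goes back to [GL89, KM93, AGS03]. Sharing samples among the tests also appears in [CL26].
- We sparsify filters by Maurey's empirical method.
- Theorem 2 uses iterative hard thresholding [BD09], and evaluation by matrix multiplication in the spirit of [NZ04].

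## 2. Preliminaries

Lists may contain repetitions. For lists $X,Y$ in $G$, let $X+Y$ be the list of all $|X||Y|$ sums, indexed by pairs, and let $X\sqcup Y$ be their concatenation.

**Probes.** Given an integer $M$, a *probe of order $r$* is a list $U_1+\dots+U_r$, where each $U_i$ has length $M$ and all entries are independent and uniform in $G$.

Its $M^r$ entries are uniform and pairwise independent. Indeed, two distinct index tuples differ in some position $i$, and the two corresponding entries of $U_i$ are independent of each other and of all other summands. So averaging a function over a probe divides its variance by $M^r$.

**Medians.** Let $R$ be odd. Suppose $R$ independent real estimates each lie in a given interval with probability at least $4/5$. By Hoeffding's inequality, their median lies outside it with probability at most $e^{-R/6}$. Complex medians are taken separately in the real and imaginary parts.

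**Clipping.** Let $\operatorname{clip}_H(y)$ be obtained from $y$ by reducing every modulus larger than $H$ to $H$, keeping the phase. Clipping does not increase $\|y\|$. For $H>0$ and $y'=\operatorname{clip}_H(y)$ we have $|y-y'|\le|y|^2/H$ pointwise. Hence

$$\|\hat y-\widehat{y'}\|_\infty\le\mathbb E|y-y'|\le\|y\|^2/H. \tag{1}$$

**Intervals.** Order the frequencies lexicographically and identify them with $0,\dots,N-1$. An *interval* is a set $[a,b)$ with $0\le a\le b\le N$. We give the endpoint $N$ the coordinates $(n_1,0,\dots,0)$. For all frequencies $f$ and endpoints $b$,

$$\mathbf 1[f<b]=\sum_{i=1}^d\mathbf 1[f_i<b_i]\prod_{j<i}\mathbf 1[f_j=b_j]. \tag{2}$$

## 3. One list of shifts filters every interval

**Lemma 4.** Let $0<\eta<1$, $L\ge\log(N/p)$ and $M\ge CL^3/\eta^2$. One can sample a list $A=(h_1,\dots,h_M)$ in $G$ and define, for every interval $I$, an operator

$$(P_Iy)(t)=\frac1M\sum_{l=1}^M w_{I,l}\,y(t+h_l)$$

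with the following properties.

- The weights satisfy $|w_{I,l}|\le4L$, and each is computable in $O(L)$ operations.
- We have $\widehat{P_Iy}(f)=g_I(f)\hat y(f)$, where $g_I(f)=\frac1M\sum_lw_{I,l}\chi_f(h_l)$.
- With probability at least $1-p/2$,

$$|g_I(f)-\mathbf 1[f\in I]|\le\eta\quad\text{for all } I \text{ and } f. \tag{3}$$

*Proof.* For $0\le\beta\le n_i$ and $r\in\mathbb Z_{n_i}$, put

$$D_{i,\beta}(r)=\frac1{n_i}\sum_{c=0}^{\beta-1}\mathbf e(-cr/n_i).$$

Fourier inversion gives $\sum_rD_{i,\beta}(r)\mathbf e(f_ir/n_i)=\mathbf 1[f_i<\beta]$. Let $|r|=\min(r,n_i-r)$. We have $|D_{i,\beta}(0)|\le1$. For $r\ne0$, summing the geometric series gives

$$|D_{i,\beta}(r)|\le\frac1{n_i|\sin(\pi r/n_i)|}\le\frac1{2|r|}.$$

Partition $\mathbb Z_{n_i}$ into the class $\{0\}$ and the nonempty classes $\{r:2^q\le|r|<2^{q+1}\}$, $q\ge0$. The class with index $q$ has at most $2^{q+1}$ elements. Thus $|D_{i,\beta}(r)|\le1/|J|$ whenever $r$ lies in the class $J$.

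There are at most $1+\log n_i\le2\log n_i$ classes in coordinate $i$. So the number $\Lambda$ of pairs $(i,J)$ is at most $2\log N\le2L$.

Draw $\xi=(i,J,h)$ as follows. Choose the pair $(i,J)$ uniformly. Choose the first $i-1$ coordinates of $h\in G$ uniformly, choose its $i$-th coordinate uniformly in $J$, and set the remaining coordinates to zero. Writing $h(j)$ for the $j$-th coordinate, define

$$W_b(\xi)=\Lambda|J|\,D_{i,b_i}(h(i))\prod_{j<i}\mathbf e(-b_jh(j)/n_j).$$

Then $|W_b|\le\Lambda$. By orthogonality of characters and (2),

$$\mathbb E\,[W_b(\xi)\chi_f(h)]=\mathbf 1[f<b].$$

This includes $b=N$, where the terms with $i>1$ vanish because $D_{i,0}=0$.

Take independent copies $\xi_1,\dots,\xi_M$, with shifts $h_1,\dots,h_M$. For fixed $(b,f)$, the empirical mean of $W_b\chi_f$ deviates from its expectation by more than $\eta/2$ with probability at most $4\exp(-M\eta^2/(16\Lambda^2))$, by Hoeffding's inequality. A union bound over the $N(N+1)$ pairs gives failure probability at most $p/2$.

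Finally, set $w_{[a,b),l}=W_b(\xi_l)-W_a(\xi_l)$. The formula for $\widehat{P_Iy}$ follows from $\chi_f(t+h)=\chi_f(t)\chi_f(h)$. ∎

## 4. The almost-linear algorithm

Fix $k,p,L,m$ as in Theorem 1. Set

$$K=36k,\qquad B=\lceil4(4K)^{1/m}\rceil,\qquad \eta=\frac1{20\sqrt B},\qquad M=\lceil CL^3/\eta^2\rceil.$$

Let $R$ be the least odd integer that is at least $C(L+m)$. We will use

$$B^m\ge4^{m+1}K,\qquad B\le10K^{1/m},\qquad 2560L^2B\le M=O(L^3B). \tag{4}$$

Draw $A$ from Lemma 4. For $0\le j<m$, let $Q_j$ be the concatenation of $R$ probes of order $m-j+1$. All these choices are independent. Define the evaluation lists

$$S_m=\varnothing,\qquad S_j=(Q_j\sqcup S_{j+1})+A.$$

By induction,

$$|S_j|=(m-j)RM^{m-j+2}. \tag{5}$$

From the values of a function $y$ on $S_j$, we can compute $P_Iy$ on $Q_j\sqcup S_{j+1}$, for any interval $I$, in $O(|S_j|)$ operations.

### 4.1 The recursion

Suppose for now that we know an upper bound $E>0$ on the squared norm of the input. Section 4.4 removes this assumption. Put

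$$E_j=E/B^j,\qquad \tau=\sqrt{E_m},\qquad H_j=E_j/\tau.$$

A call at depth $j$ concerns a function $y$ defined on all of $G$, but it receives only the table of $y$ on $S_j$. The intended invariant is $\|y\|^2\le E_j$.

**Procedure Solve$(j,y)$.** If $j=m$, return $0$. Otherwise do the following.

1. **Clip.** Let $y'=\operatorname{clip}_{H_j}(y)$. For an interval $I$, write $u_I=P_Iy'$.

2. **Cut by energy.** Let $\mathcal E(I)$ be the median, over the $R$ probes in $Q_j$, of the average of $|u_I|^2$. Call $I$ *light* if $\mathcal E(I)\le E_{j+1}/2$. Empty intervals are light. Start with $a=0$ and repeat while $a<N$:
   - If $[a,N)$ is light, make it a *light piece* and stop.
   - Otherwise use bisection to find $b\in[a,N)$ such that $[a,b)$ is light and $[a,b+1)$ is not. Make $[a,b)$ a light piece if it is nonempty. Make $\{b\}$ a *pivot piece*, and set $a=b+1$.

3. **Form the children.** For a light piece $I$, put $c_I=0$ and $y_I=u_I$. For a pivot piece $I=\{b\}$, let $c_I$ be the median, over the probes in $Q_j$, of the average of $u_I\overline{\chi_b}$, and put $y_I=u_I-c_I\chi_b$.

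4. **Recurse.** For each piece $I$, tabulate $y_I$ on $S_{j+1}$ and compute $z_I=\text{Solve}(j+1,y_I)$.

5. **Merge.** Return the vector $z$ defined on each piece $I$ by
$$z(f)=\frac{z_I(f)+c_I}{g_I(f)}\qquad(f\in I).$$
Only entries with a nonzero numerator are computed.

The bisection maintains two endpoints, of which the lower gives a light interval and the upper does not. It does not require $\mathcal E$ to be monotone. The pieces partition $[0,N)$. Each recursive call works on the whole frequency range, and its output outside $I$ is discarded.

The whole algorithm aborts and returns zero if some call finds $5B$ pivots, or meets a denominator of modulus less than $1/2$. Thus every call has at most $10B$ children.

### 4.2 Correctness

**Lemma 5.** Fix filters satisfying (3), a depth $j<m$, and a function $y$ with $\|y\|^2\le E_j$. With probability at least $1-3N^2e^{-R/6}$ over $Q_j$, the call finds fewer than $5B$ pivots and every child satisfies $\|y_I\|^2\le E_{j+1}$.

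*Proof.* Write $E'=E_{j+1}$. Then $\eta\|y'\|\le\eta\sqrt{E_j}=\sqrt{E'}/20$. By (3) and Parseval's identity,

$$\|u_I\|\le\|\widehat{y'}\mathbf 1_I\|_2+\sqrt{E'}/20. \tag{6}$$

*The energy estimates.* Fix $I$ and let $\mu=\|u_I\|^2$. Since $|u_I|\le4LH_j$ pointwise, the variance of $|u_I(t)|^2$ is at most $16L^2H_j^2\mu$. Also $H_j^2/E'=B^{m-j+1}$.

By Chebyshev's inequality, the average over one probe differs from $\mu$ by more than $\frac14\max(\mu,E')$ with probability at most

$$\frac{256L^2H_j^2}{E'M^{m-j+1}}=256L^2\Big(\frac BM\Big)^{m-j+1}\le\frac1{10}.$$

There are at most $N^2$ nonempty intervals. So, except with probability $N^2e^{-R/6}$,

$$\big|\mathcal E(I)-\|u_I\|^2\big|\le\tfrac14\max(\|u_I\|^2,E')\quad\text{for all } I. \tag{7}$$

*Light pieces.* If $\|u_I\|^2>E'$, then (7) gives $\mathcal E(I)>3E'/4$. So every light piece has $\|y_I\|^2\le E'$.

*The number of pivots.* If $\|u_I\|^2\le E'/4$, then (7) shows that $I$ is light. By (6), every interval that is not light therefore satisfies

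$$\|\widehat{y'}\mathbf 1_I\|_2^2>\big(\tfrac12-\tfrac1{20}\big)^2E'>E'/5.$$

The intervals $[a,b+1)$ that produce the pivots are disjoint and not light. Since $\|y'\|^2\le BE'$, there are fewer than $5B$ of them.

*Pivot pieces.* Fix any frequency $b$ and let $u=u_{\{b\}}$. The variable $u(t)\overline{\chi_b(t)}$ has mean $\hat u(b)$ and variance

$$\sum_{f\ne b}|\hat u(f)|^2\le\eta^2\|y'\|^2\le E'/400.$$

Its average over a probe is within $\sqrt{E'}/2$ of $\hat u(b)$ with probability at least $99/100$. So, except with probability $2Ne^{-R/6}$, the median $c$ satisfies $|c-\hat u(b)|^2\le E'/2$ simultaneously for all $b$. In that case

$$\|u-c\chi_b\|^2\le E'/2+E'/400\le E'.$$

Adding the failure probabilities proves the lemma. ∎

**Lemma 6.** Fix filters satisfying (3) and a function $y$ with $\|y\|^2\le E$. Except with probability $3m(10B)^mN^2e^{-R/6}$, Solve$(0,y)$ does not abort and returns $z$ with $\|\hat y-z\|_\infty\le\sqrt{E/K}$.

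*Proof.* Reveal $Q_0,Q_1,\dots$ in order. The functions at depth $j$, viewed as functions on all of $G$, are determined by the input, $E$, the filters, and $Q_0,\dots,Q_{j-1}$. They are therefore independent of $Q_j$.

Apply Lemma 5 to each of the at most $(10B)^j$ calls at depth $j$, and take a union bound. With the stated probability, every call satisfies its invariant and finds fewer than $5B$ pivots. By (3), every denominator has modulus at least $1-\eta\ge\frac12$. So there is no abort.

Let $\Delta_j$ be the largest $\ell_\infty$ error of a call at depth $j$. At depth $m$ the function has norm at most $\tau$ and the output is zero, so $\Delta_m\le\tau$.

Consider a call at depth $j<m$. For either kind of piece and every $f\in I$,

$$\widehat{y_I}(f)+c_I=g_I(f)\,\widehat{y'}(f).$$

Hence $|z(f)-\widehat{y'}(f)|\le2\Delta_{j+1}$. By (1), clipping changes each coefficient by at most $E_j/H_j=\tau$. Thus $\Delta_j\le2\Delta_{j+1}+\tau$. Using (4),

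$$\Delta_0\le2^{m+1}\tau=\sqrt{4^{m+1}E/B^m}\le\sqrt{E/K}.\qquad∎$$

### 4.3 Running time

**Lemma 7.** Solve$(0,y)$ always uses $O(m^2M^{m+3})$ operations.

*Proof.* A call at depth $j$ makes $O(BL)$ energy tests and forms $O(B)$ children. Each test or child costs $O(|S_j|)$. This includes computing the weights and character values, because $d\le L\le M$.

By (5) and $M\ge20B$, the total cost of these steps is

$$O\Big(\sum_{j<m}(10B)^j\cdot BL\cdot mRM^{m-j+2}\Big)=O(mBLR\,M^{m+2})=O(m^2M^{m+3}).$$

Generating the lists $S_j$ fits within the same bound.

Every nonzero output entry originates at a pivot. There are at most $2(10B)^m\le M^m$ pivots in total. Each entry passes through at most $m$ merges, and each merge evaluates $g_I(f)$ for it in $O(ML)$ operations. Merging therefore costs $O(mM^{m+2})$. ∎

### 4.4 Removing the energy bound

The norm $\|x\|$ cannot be estimated from few samples, because $x$ may have rare spikes. As in [CKSZ17], it suffices to estimate the part of the energy that matters for recovery.

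Take $R$ further independent probes of order $m+2$. Let $E$ be twice the median of their averages of $|x|^2$, and put $x'=\operatorname{clip}_{\sqrt{KE}}(x)$.

**Lemma 8.** With probability at least $1-e^{-R/6}$,

$$\|x'\|^2\le E\le20\|x\|^2\qquad\text{and}\qquad\|\hat x-\widehat{x'}\|_\infty\le\|x\|/\sqrt K.$$

*Proof.* For $\lambda>0$ let $\psi(\lambda)=\mathbb E_t\min(|x(t)|^2/\lambda,\,K)$. This function is continuous, nonincreasing, and tends to zero. Let $\lambda^*=\inf\{\lambda>0:\psi(\lambda)\le1\}$.

If $\lambda^*>0$, then $\psi(\lambda^*)=1$. The variable $\min(|x|^2/\lambda^*,K)$ then has mean $1$ and variance at most $K$. Since $M^{m+2}\ge40K$, its average over a probe is at least $1/2$ with probability at least $9/10$. In that case the average of $|x|^2$ is at least $\lambda^*/2$. This last bound holds trivially if $\lambda^*=0$.

By Markov's inequality, the average of $|x|^2$ is at most $10\|x\|^2$ with probability at least $9/10$. So with probability at least $1-e^{-R/6}$ we have $\lambda^*\le E\le20\|x\|^2$. Assume this holds.

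- If $E>0$, then $\psi(E)\le1$. This gives $\|x'\|^2=E\psi(E)\le E$ and $\Pr_t[x\ne x']\le1/K$.
- If $E=0$, then $x'=0$ and $\lambda^*=0$. Letting $\lambda\to0$ in $\psi(\lambda)\le1$ gives $\Pr_t[x\ne0]\le1/K$.

In both cases, Cauchy–Schwarz gives

$$\|\hat x-\widehat{x'}\|_\infty\le\mathbb E\big[|x|\,\mathbf 1[x\ne x']\big]\le\|x\|/\sqrt K.\qquad∎$$

**Proof of Theorem 1.** Query $x$ on $S_0$ and on the probes of Lemma 8. These locations do not depend on $x$. Compute $E$. Return zero if $E=0$, and otherwise return Solve$(0,x')$.

By Lemmas 4, 6 and 8, the failure probability is at most

$$p/2+\big(1+3m(10B)^mN^2\big)e^{-R/6}\le p.$$

Here we used $(10B)^m\le100^mK$ and $R\ge C(L+m)$. On success the error is at most

$$(1+\sqrt{20})\,\|x\|/\sqrt K\le\|x\|/\sqrt k.$$

By Lemma 7 and (4), the cost is $O(m^2M^{m+3})\le k^{1+3/m}(CL)^{3m+9}$. ∎

We also need the shape of the sample set. Unrolling its definition shows that $S_0$ is the concatenation, over $j<m$, of the lists $Q_j+A+\dots+A$ with $j+1$ copies of $A$. Each probe in $Q_j$ thus contributes a sum of $m+2$ lists of length $M$. The probes of Lemma 8 have the same form. Splitting the summands into two halves gives the following.

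**Observation 9.** The query locations consist of $(m+1)R$ lists of the form $X+Y$, with $|X|=|Y|=M^{(m+2)/2}$.

## 5. Error relative to the tail

### 5.1 Evaluating a sparse signal on the samples

Let $\omega(1,\kappa,1)$ be the exponent of multiplying an $n\times n^\kappa$ matrix by an $n^\kappa\times n$ matrix over $\mathbb C$. We use the following result of Uznański [Uzn26, Corollary 1.2], which extends the bound $\omega\le9/4$ of [OAI26]:

$$\omega(1,\kappa,1)\le1+\kappa+\frac1{4\kappa}\qquad(\kappa\ge\tfrac12). \tag{8}$$

In particular, $\omega(1,2,1)\le25/8$ and $\omega(1,\frac12,1)=2$.

**Lemma 10.** Fix $\gamma'>0$. Let $z$ be $s$-sparse, and let $|X|=|Y|=n\ge\sqrt s$. The function $\sum_fz(f)\chi_f$ can be evaluated on $X+Y$ in $O(n^2s^{9/16+\gamma'}\log N)$ operations. If $s\le\sqrt n$, then $O(n^{2+\gamma'}\log N)$ operations suffice.

*Proof.* The value at $t+t'$ is $\sum_f\chi_f(t)\cdot z(f)\chi_f(t')$. So the table of values is the product of an $n\times s$ matrix and an $s\times n$ matrix. These can be built in $O(nsd)=O(n^2\sqrt s\log N)$ operations.

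Cut the product into $O(n^2/s)$ products of shape $\lceil\sqrt s\rceil\times s\times\lceil\sqrt s\rceil$. By (8), each costs $O(s^{25/16+\gamma'})$.

If $s\le\sqrt n$, building the matrices costs $O(n^{3/2}\log N)$, and we apply $\omega(1,\frac12,1)=2$ to the whole product. ∎

This is the only use of (8). Subquadratic time does not depend on it. For $s=k$, the exponent in Theorem 2 is in general $\omega(1,2,1)/2\le(\omega+1)/2$, which is below $1.91$ already with Strassen's algorithm.

There is no conflict with the lower bound of [BKM+23], which concerns arbitrary evaluation points. Ours form sumsets.

### 5.2 Iteration

**Lemma 11.** If $\|\hat x-v\|_\infty\le\nu$, then $\|\hat x-\operatorname{top}_s(v)\|_2\le\sigma_s+3\nu\sqrt s$.

*Proof.* Let $F$ and $F'$ index the $s$ largest entries of $\hat x$ and of $v$, respectively. Match $F\setminus F'$ bijectively with $F'\setminus F$. For a matched pair $(f,f')$,

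$$|\hat x(f)|\le|v(f)|+\nu\le|v(f')|+\nu\le|\hat x(f')|+2\nu.$$

By the triangle inequality, the norm of $\hat x$ outside $F'$ is at most $\sigma_s+2\nu\sqrt s$. The error on $F'$ has norm at most $\nu\sqrt s$. ∎

**Proof of Theorem 2.** Let $m$ be the least even integer with $3/m\le\gamma/2$, and set $z_0=0$. For $i=0,\dots,T$, apply Theorem 1 to the residual

$$r_i=x-\sum_fz_i(f)\chi_f.$$

Use parameter $36k$, failure probability $p/(T+1)$, and fresh randomness. Call the result $w_i$, and put

$$v_i=z_i+w_i,\qquad z_{i+1}=\operatorname{top}_s(v_i).$$

Output $v_T$. All query locations can be drawn in advance, so the algorithm is nonadaptive.

Each residual is independent of the randomness of its own round. So all rounds succeed with probability at least $1-p$. In that event

$$\|\hat x-v_i\|_\infty\le\frac{\|r_i\|}{6\sqrt k}.$$

Since $s\le k$, Lemma 11 gives $\|r_{i+1}\|\le\sigma_s+\|r_i\|/2$. Hence $\|r_T\|\le2\sigma_s+\delta\|x\|$, and $v_T$ has the required accuracy.

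Apart from evaluating the residual, each round takes $\tilde O(k^{1+\gamma/2})$ queries and operations. By Observation 9, the residual is needed on $\tilde O(1)$ lists $X+Y$ with $|X|=|Y|=n$, where

$$k\le n^2=\tilde O(k^{1+\gamma/2}).$$

Lemma 10 with $\gamma'=\gamma/2$ evaluates it there in $\tilde O(k^{1+\gamma}s^{9/16})$ operations. If $s\le k^{1/4}$, then $s\le\sqrt n$, and the second bound of Lemma 10 gives $\tilde O(k^{1+\gamma})$. ∎

**Proof of Corollary 3.**

1. Apply Theorem 1 with parameter $\lceil9k/\delta^2\rceil$, keep the top $k$ entries, and use Lemma 11. For the second assertion take $\delta=\varepsilon/(2\rho)$, where we may assume $\rho\ge1$.
2. Apply Theorem 2 with $(s,k)$ replaced by $(k,\lceil9k/\varepsilon^2\rceil)$, keep the top $k$ entries, and use Lemma 11.
3. Apply Theorem 2 with $s=k$. Here $\sigma_k=0$ and $\|x\|\le\sqrt k/(3\delta)$, so every entry has error at most $1/3$. Round to the nearest Gaussian integer. ∎

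## 6. The remaining gap

Every step in Theorem 2 takes almost-linear time except Lemma 10. Evaluating sparse signals on general iterated sumsets faces the following obstacle.

**Proposition 12.** Let $c\ge1$. Suppose that every signal on $\mathbb Z_n^r$ with a given $2^r$-sparse spectrum can be evaluated on $\{0,1\}^r$ in $2^{cr}\operatorname{poly}(r,n)$ operations. Then Max-Cut on $2r$ vertices can be solved in $2^{cr}\operatorname{poly}(r)$ operations.

*Proof.* Let $n$ be one more than the number of edges. Describe a cut by $(\alpha,t)\in\{0,1\}^r\times\{0,1\}^r$. Its size has the form $a(\alpha)+\langle\varphi(\alpha),t\rangle+b(t)$, where $a,b$ and the vector $\varphi$ are integer-valued and computable in polynomial time.

For each $q\in\mathbb Z_n$, evaluate $\sum_\alpha\mathbf e(qa(\alpha)/n)\chi_{q\varphi(\alpha)}(t)$ on $\{0,1\}^r$. Multiply by $\mathbf e(qb(t)/n)$ and sum over $t$. Fourier inversion in $q$ then gives the number of cuts of each size. ∎

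With $\omega\le9/4$, Williams's Max-Cut algorithm [Wil05] corresponds to $c=3/2$, while Lemma 10 gives $c=25/16$. Proposition 12 concerns only the evaluation subroutine and is not a lower bound for sparse recovery. Whether almost-linear time is possible at every signal-to-noise ratio remains open.
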